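\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage{enumitem}
\setenumerate[1]{label=(\roman*)}
\usepackage{fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=red]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathbb{K}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calX}{\mathcal{X}}
\newcommand{\calZ}{\mathcal{Z}}
\newcommand{\sfB}{\mathsf{B}}
\newcommand{\sfW}{\mathsf{W}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lv}[1]{\langle #1\rangle}
\renewcommand\le{\leqslant}
\renewcommand\ge{\geqslant}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{introthm}{Theorem}
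\newtheorem{introcor}[introthm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\numberwithin{equation}{subsection}

\title{Surface subgroups of non-archimedean lattices of rank at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be an almost simple algebraic group of rank at least three over a non-archimedean local field $k$ of any characteristic.
We prove that every lattice of $G(k)$, cocompact or not, contains an undistorted copy of the fundamental group of the closed orientable surface of genus two.
We first construct an explicit pair of pants in $\SL_4(k)$ and in $\Sp_6(k)$ whose three boundary elements have two largest eigenvalues of the same absolute value.
We then approximate it in the lattice and double it along its boundary.
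The resulting homomorphism is injective because suitable matrix coefficients are sums with a single term of largest absolute value.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The search for fundamental groups of closed hyperbolic surfaces inside lattices began in the topology of $3$-manifolds. J.~Kahn and V.~Markovic \cite{KM12} proved that every cocompact lattice of $\PSL_2(\mathbb C)$ contains such a \emph{surface subgroup}, by assembling pairs of pants produced by the mixing of the frame flow. Their theorem was extended to other groups of rank one by U.~Hamenst\"adt \cite{Ham15} and by Kahn and Z.~Rao \cite{KR25}, and to a large class of real semisimple groups by Kahn, F.~Labourie and S.~Mozes \cite{KLM24}. Very recently, Q.~Luo and C.~Yu \cite{LY26} found surface subgroups of genus two in the cocompact lattices of $\PSL_n(\R)$, for $n>3$.

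The same problem arises for a simple group over a non-archimedean local field $k$. In rank one the answer is negative, since a torsion-free discrete subgroup acts freely on a tree and is therefore free. In higher rank, one of the main archimedean tools is missing: flag varieties over $k$ are totally disconnected and contain no limit circle, so that a surface group has no Anosov representation.

Few discrete subgroups of infinite covolume appear in the literature on this setting. D.~Fisher, M.~Larsen, R.~Spatzier and M.~Stover \cite{FLSS18} raised the question of free actions of surface groups on products of locally finite trees. S.~Douba, D.~Kubrak and K.~Tsouvalas \cite{DKT25} found free products of free abelian groups in all lattices of $\SL_3(k)$. Tsouvalas \cite{Tso26} then treated general free products, and obtained quasi-isometric embeddings of doubles of free groups over the field $k(t)$ with its Gauss valuation, which is not locally compact. He records as an open problem the existence, in some semisimple group over $k$, of a discrete hyperbolic subgroup that is not virtually free.

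\medbreak

This paper deals with the more rigid question in which the surface group has to lie in a lattice given in advance. We answer it in every rank greater than two.

\begin{introthm}[Theorem~\ref{thm:main}]\label{introthm:main}
Let $k$ be a non-archimedean local field and let $G$ be a connected almost $k$-simple algebraic group of $k$-rank at least $3$. Every lattice of $G(k)$ contains an undistorted subgroup isomorphic to the fundamental group of the closed orientable surface of genus $2$.
\end{introthm}

There is no restriction on the characteristic or on the residue field of $k$, the group $G$ need not be split, and the lattice need not be cocompact. Passing to finite covers gives every genus $g\ge2$. Here are some special cases.

\begin{introcor}
The following groups contain undistorted surface subgroups of genus $2$:
\begin{enumerate}
\item all lattices of $\PGL_d(k)$ with $d\ge4$, including those that come from division algebras;
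\item the groups $\SO_n(\Z[1/p])$, for $n\ge7$ and $p$ an odd prime;
\item the finite index subgroups of $\SL_4(\mathbb F_q[t])$ and $\Sp_6(\mathbb F_q[t])$.
\end{enumerate}
\end{introcor}

\medbreak

Let us describe the method. We take a pair of pants in the lattice and glue it to a second copy of itself, bending along each boundary curve by a large element of its centralizer in the lattice. A matrix coefficient of the resulting representation is a sum of many terms, and it is enough to show that only one of them has maximal absolute value.

Two features of the construction make this possible. First, the two largest eigenvalues of each boundary element have the same absolute value, and we bend in the plane spanned by their eigenvectors. The position of these eigenvectors in the plane is a free parameter, which we use to make certain coefficients very small. Second, the competition between the terms is governed by a system of partial translations of intervals. The small coefficients open gaps in these intervals, and all the relevant orbits fall into the gaps before two terms can tie. The precision required of the pair of pants does not depend on its size, so that mixing suffices to find it in the lattice.

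Several of the ingredients are classical. Pairs of pants are obtained from mixing as in \cite{KM12}. Proving the faithfulness of a bent amalgam by isolating a leading term goes back to P.~Shalen \cite{Sha79}, whose bending parameter is transcendental. Bending by elements of a lattice is a familiar source of thin subgroups of real groups, see for instance \cite{BL20}. Our contribution is the control of leading terms over a finite residue field, where no transcendental residue is available, for bending elements that belong to the lattice. The argument needs rank three, and we leave the case of rank two open.

\medbreak

Section~\ref{sec:prelim} collects facts about ultrametric products, algebraic groups and the surface of genus two. In Section~\ref{sec:model}, we build the model pair of pants and estimate its coefficients. Section~\ref{sec:routes} proves the uniqueness of the leading term. In Section~\ref{sec:lattice}, we move the model into a lattice and prove Theorem~\ref{introthm:main}.

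\section{Preliminaries}\label{sec:prelim}

Let $k$ be a non-archimedean local field, with ring of integers $\calO$, uniformizer $\varpi$ and residue field of cardinality $q$. We take $|\varpi|=q^{-1}$ and set $\lv{x}:=\log_q|x|$. All norms are ultrametric, $k^n$ carries the maximum norm, and linear maps carry operator norms. We write $x\asymp y$ when $x/y$ is bounded above and below by positive constants.

\subsection{Straight products}

\begin{definition}
Let $(A_1,\dotsc,A_n)$ be a sequence of non-zero composable linear maps, and set $A_{[i,j]}:=A_j\dotsm A_i$. For $C\ge1$, we call the sequence \emph{$C$-straight} if
\[\|A_{[j+1,l]}\|\,\|A_{[i,j]}\|\le C\,\|A_{[i,l]}\|\quad\text{for all } i\le j<l.\]
\end{definition}

\begin{lemma}\label{lem:straight}
Let $(A_1,\dotsc,A_n)$ be $C$-straight. Then $\|A_{[1,n]}\|\ge C^{1-n}\prod\|A_i\|$. If $\|A'_i-A_i\|\le\delta\|A_i\|$ for all $i$, with $C^2\delta<1$, then
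\[\|A'_{[i,j]}-A_{[i,j]}\|\le C^2\delta\,\|A_{[i,j]}\|\quad\text{for all } i\le j,\]
and $(A'_1,\dotsc,A'_n)$ is $C$-straight.
\end{lemma}
\begin{proof}
The first inequality follows by induction. For the second one, expand the product of the maps $A_i+(A'_i-A_i)$. A term with $r\ge1$ errors is cut into at most $2r+1$ pieces, hence has norm at most $\delta^rC^{2r}\|A_{[i,j]}\|$. The ultrametric inequality gives the bound, which implies $\|A'_{[i,j]}\|=\|A_{[i,j]}\|$.
\end{proof}

In particular, a coefficient of $A_{[1,n]}$ of absolute value at least $\|A_{[1,n]}\|/C'$ has relative error at most $C'C^2\delta$, whatever the length $n$.

\subsection{Two split subgroups}\label{sec:cases}

Let $G$ be a simply connected absolutely almost simple $k$-group of rank at least $3$, with relative root system $\Phi$. By \cite[Th\'eor\`eme~7.2]{BT65}, $G$ contains a split reductive subgroup whose maximal torus is a maximal split torus of $G$ and whose roots are the $\chi\in\Phi$ with $2\chi\notin\Phi$. We define a group $H$ with diagonal torus $A$, a morphism $H\to G$ with finite kernel, and a $k$-representation $V$ of $G$. The diagonal entries of $A$ are denoted by $\eps_i$.

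\medbreak

$\bullet$ \emph{Case} (A): $\Phi$ is not of type $C_n$ or $BC_n$. Its long roots then contain a closed subsystem of type $A_3$. We take $H=\SL_4$ and $V=\Lie(G)$. A root outside the subsystem pairs with the coroots of $H$ to $0$ or $\pm1$. The weights of $A$ in $V$ are therefore the roots $\eps_i-\eps_j$, which we call \emph{extreme}, and some of the weights $0$, $\pm\eps_i$, $\eps_i+\eps_j$ ($i\ne j$).

\medbreak

$\bullet$ \emph{Case} (C): $\Phi$ is of type $C_n$ or $BC_n$. By the classification over local fields \cite[\S4]{Tit79}, $G$ is a classical group. We take $H=\Sp_6$, and we let $V$ be the natural module of $G$, viewed over $k$. The weights of $A$ in $V$ are $\pm\eps_1,\pm\eps_2,\pm\eps_3$, which we call \emph{extreme}, and possibly $0$.

\medbreak

We write the standard representation of $H$ as $W\oplus W'$, with $W=k^3$, and $W'=k$ or $k^3$ respectively. For $x\in\GL_3(k)$, we set $m(x):=\diag(x,\det x^{-1})$ in case (A) and $m(x):=\diag(x,{}^tx^{-1})$ in case (C). We also set $D(t):=m(tI_3)$. An element $h$ of $H(k)$ and its image in $G(k)$ are denoted by the same letter. We write $\|h\|$ for its norm as a matrix and $\|h\|_V$ for its norm on $V$.

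We endow $V$ with the norm defined by an $\calO$-lattice that is a module for the split group scheme $H$ over $\calO$ (see \cite[I.10.4]{Jan03}). It is $H(\calO)$-invariant, and the weight decomposition is orthogonal.

\begin{lemma}\label{lem:blocks}
Let $h\in H(k)$.
\begin{enumerate}
\item We have $\|h\|_V=\|h\|\,\|h^{-1}\|$ in case \textup{(A)} and $\|h\|_V=\|h\|$ in case \textup{(C)}.
\item The block of $h$ between two extreme weight spaces of $V$ is a scalar multiple of an isometry. The scalar is $h_{i'i}(h^{-1})_{jj'}$ from $\eps_i-\eps_j$ to $\eps_{i'}-\eps_{j'}$ in case \textup{(A)}, and $h_{i'i}$ from $\eps_i$ to $\eps_{i'}$ in case \textup{(C)}.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (i) follows from $H(k)=H(\calO)A(k)H(\calO)$, as all the weights lie in the convex hull of the extreme ones. For (ii), we multiply $h$ by representatives of the Weyl group in $H(\calO)$ and assume that both weights are the highest weight $\chi$. For $h=u^-au^+$ in the big cell, the block is $\chi(a)$ times the identity, and $\chi(a)$ is the stated scalar. The big cell is dense, and the result follows.
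\end{proof}

\subsection{A closing lemma}

Let $G_0\subset G_1$ be the centralizers of $A$ and of $D$ in $G(k)$. The following variant of the usual closing lemma also applies to $H$ in place of $G$, with $G_0=A(k)$.

\begin{lemma}\label{lem:closing}
Let $(\delta_i)_{i\in\Z/r\Z}$ be diagonal matrices in $\GL_3(k)$ whose product has distinct eigenvalues. For every neighborhood $K$ of $1$ in $G(k)$, there is a neighborhood $K'$ of $1$ with the following property. If the $|t_i|$ are large enough and $y_i\in K'D(t_i)m(\delta_i)K'$, then there exist $x_i\in K$ such that
\[x_{i+1}^{-1}y_ix_i\in D(t_i)m(\delta_i)\,(K\cap G_0)\quad\text{for all } i.\]
\end{lemma}
\begin{proof}
Let $P^\pm=G_1U^\pm$ be the opposite parabolic subgroups defined by $D$, with $U^-$ contracted under conjugation by $D(t)$ as $|t|\to\infty$. Let $K'$ be a small compact open subgroup that is the product, in either order, of its intersections with $U^-$, $G_1$ and $U^+$. Set $a_i:=D(t_i)m(\delta_i)$.

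For large $|t_i|$, the element $y_i^{\pm1}$ is a contraction of $K'P^\pm/P^\pm$. We obtain periodic sequences of points in both sets. Since $K'$ acts transitively on their product, there are $x_i\in K'$ with $x_{i+1}^{-1}y_ix_i\in G_1$. We also have $a_i^{-1}(K'\cap U^+)a_i\subset K'$, hence
\[K'a_iK'\subset U^-(K'\cap G_1)\,a_i\,(K'\cap G_1)U^+.\]
By uniqueness of the decomposition in $U^-G_1U^+$, we are reduced to the case where $y_i=D(t_i)z_i$, with $z_i\in G_1$ close to $m(\delta_i)$.

Set $a:=m(\delta_r\dotsm\delta_1)$. The only non-zero weights of $A$ in $\Lie(G)$ that vanish on $D$ are the $\eps_i-\eps_j$ with $i,j\le3$, and none of them takes the value $1$ at $a$. The map $(x,l)\mapsto xalx^{-1}$ from $G_1\times G_0$ to $G_1$ is thus a submersion at $(1,1)$. Choose $x_1$ and $l$ close to $1$ with $z_r\dotsm z_1=x_1alx_1^{-1}$, and set $x_{i+1}:=z_ix_im(\delta_i)^{-1}$ for $1\le i<r$. As $D$ is central in $G_1$, these elements have the required property.
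\end{proof}

\subsection{The surface of genus two}\label{sec:surface}

Consider the Cayley tree of the free group on $b$ and $c$, with its oriented labelled edges. Paths are composed from right to left, like matrices.

A \emph{corner} is a pair $i=(e,f)\in\{b,c\}^2$, thought of as an incoming edge $e$ followed by an outgoing edge $f$. Its \emph{successor} is $i^+:=(f,e)$. A \emph{line} is a bi-infinite directed path in which each corner is followed by its successor. A line has \emph{type} $b$ or $c$ if all its edges have this label, and is then called \emph{black}. Otherwise, its labels alternate: it has type $a$ and is called \emph{white}. The four corners at a vertex lie on four distinct lines. Two distinct lines share at most one edge, and each edge lies on one black line and one white line.

Let $\calX$ be the square complex with two vertices $1$ and $2$, called \emph{sides}, two loops $b$ and $c$ at each of them and, for each corner $i=(e,f)$, an edge $\tau_i$ from $1$ to $2$ and a square
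\begin{equation}\label{eq:square}
\tau_{i^+}f=f\tau_i.
\end{equation}
It is the double of a pair of pants with boundary curves $b$, $c$ and $bc$, hence a closed orientable surface of genus $2$. The side opposite to $\sigma$ is denoted by $\bar\sigma$.

\begin{definition}
A \emph{seam} is a triple $(i,g,j)$ on one of the sides, where $g$ is a shortest path in the tree between two distinct lines, and $i$ and $j$ are the corners of these lines at its endpoints. The seam \emph{overlaps} if the two lines share an edge. The path $g$ is then trivial, and sits at the head or at the tail of this edge. Unless otherwise stated, we use the head.

A \emph{crossing} from $i$ to $j$ is a path $\tau_j^{\pm1}w$, where $w$ runs along a line, in either direction, from a corner $i$ to a corner $j$. A \emph{chain} is a path in $\calX$ made of $r\ge2$ crossings separated by $r-1$ seams, with matching corners and sides.
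\end{definition}

By \eqref{eq:square}, the reverse of a chain may be viewed as a chain.

\begin{lemma}\label{lem:chain}
Every edge path in $\calX$ is homotopic to a chain, after one edge has been added at each of its ends.
\end{lemma}
\begin{proof}
Take a representative with the least number of edges $\tau_i^{\pm1}$. By \eqref{eq:square}, the subpath between two consecutive such edges joins two distinct lines. Since four lines pass through each vertex, we may add an edge $\tau_i^{\pm1}$ at both ends and keep this property. Each subpath is homotopic to a seam preceded and followed by paths along the two lines, and \eqref{eq:square} allows us to absorb the latter in the crossings.
\end{proof}

\section{A model pair of pants}\label{sec:model}

We now define two elements of $H(k)$. They depend on parameters that are chosen in the following order: a small scalar $\nu$, a large integer $\theta$, a small scalar $\epsilon$, and two large scalars $t_b$ and $t_c$.

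\subsection{Three matrices of size two}\label{sec:two}

Set $\omega:=\varpi^{-1}$ and $\gamma:=\diag(1,\varpi)$. Consider the vectors and linear forms
\[x_b=\begin{pmatrix}1\\1\end{pmatrix},\quad
x_c=\begin{pmatrix}1\\0\end{pmatrix},\quad
y=\begin{pmatrix}1-\omega\\-\omega\end{pmatrix},\quad
x_a=\gamma^{-1}(x_b+y),\quad
\varphi_b=(\omega,1-\omega),\quad \varphi_c=(1,0).\]
For $\nu\in k$ small, define $\beta$ and $\alpha$ by
\[\beta x_b=x_b,\quad \beta y=\nu y,\qquad \alpha x_a=x_a,\quad \alpha\gamma^{-1}y=\nu y.\]
Let $\varphi_a$ be the $\alpha$-invariant form with $\varphi_a(x_a)=1$. Thus, for each type $\star\in\{a,b,c\}$, the vector $x_\star$ and the form $\varphi_\star$ are fixed by the corresponding matrix $\alpha$, $\beta$ or $\gamma$, and $\varphi_\star(x_\star)=1$. We set $\kappa_\star:=\varphi_a(x_\star)$.

For $\nu\ne0$, the matrix $R:=\beta^{-1}\alpha\gamma^{-1}$ fixes the vector $y$, which spans $\ker\varphi_b$. It follows that
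\[\alpha=\beta R\gamma,\qquad R=1+\xi\varphi_b,\qquad\text{where } \xi:=\beta^{-1}x_a-x_b-y.\]

\begin{notation}
We turn a directed path into a word in $\alpha,\beta,\gamma$ by replacing every edge $c$ followed by an edge $b$ with one letter $\alpha$, and the remaining edges $b$ and $c$ with $\beta$ and $\gamma$. For a finite path $w$, we let $Q(w)$ be the product of these letters.

Let $u$ be a non-empty directed path whose infinite ends, if any, lie on lines. A \emph{core} of $u$ is a non-empty finite subpath whose complement consists of at most two rays contained in lines. In the word of $u$, replace an infinite initial end of type $\star$ with $x_\star$, and an infinite terminal end of type $\star$ with $\varphi_\star$. Put $\xi$ at a finite initial end and $\varphi_b$ at a finite terminal end. The product is a scalar, denoted by $r(u)$.

We call $u$ \emph{exceptional} if it is bi-infinite, follows a black line up to some edge, and then follows the white line through this edge.
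\end{notation}

\begin{lemma}\label{lem:two}
For every small enough $\nu\ne0$, the following estimates hold with constants independent of the paths.
\begin{enumerate}
\item The norms $\|Q(w)\|$ are bounded away from $0$, and $\|Q(w'w)\|\asymp\|Q(w')\|\,\|Q(w)\|$.
\item If $w$ is a core of $u$, then $|r(u)|\asymp\|Q(w)\|$.
\item Let $u$ be bi-infinite, going from a line of type $\star$ to a different line of type $\star'$. If $u$ is exceptional, then $r(u)=\kappa_\star/\kappa_{\star'}$. Otherwise,
\[|\kappa_\star/\kappa_{\star'}|\le|r(u)|\le q\,|r(u)-\kappa_\star/\kappa_{\star'}|.\]
\end{enumerate}
\end{lemma}
\begin{proof}
Let us first take $\nu=0$, so that $\beta=x_b\varphi_b$, $\alpha=x_a\varphi_a$ and $\varphi_a=\varphi_b\gamma$. A direct computation gives the following absolute values.
\[\begin{array}{c|cccc}
v&|\varphi_b v|&|\varphi_b\gamma v|&|\varphi_b\gamma^nv|,\ n\ge2&|\varphi_cv|\\ \hline
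x_b&1&q&q&1\\
x_c&q&q&q&1\\
x_a&q^3&1&q^2&q\\
x_a-x_b&q^3&q&q^2&q\\
y&0&q^2&q^2&q
\end{array}\]
A word in $\alpha,\beta,\gamma$ is either a power of $\gamma$, or a matrix $\gamma^nx\varphi\gamma^{n'}$, with $x\in\{x_a,x_b\}$ and $\varphi\in\{\varphi_a,\varphi_b\}$, multiplied by scalars from the first and third rows. The matrices $\gamma^n$ and $\gamma^nx\varphi\gamma^{n'}$ have norm $\asymp1$. Consequently, the words are uniformly straight and their norms are bounded away from $0$.

As $\nu$ tends to $0$, the vector $\beta\xi$ tends to $x_a-x_b$, and $\nu\xi$ tends to a non-zero multiple of $y$. At a finite initial end of $u$, we use the first limit if the first letter is $\beta$. Otherwise, we use the second one and consider $\nu r(u)$. The zero entry of the table then never occurs, and the limit scalar is comparable to $\|Q(w)\|$. Lemma~\ref{lem:straight} now gives (i) and (ii) for any fixed small $\nu\ne0$. Indeed, the letters are then invertible, so that cutting a letter $\alpha$ in two changes the norms by bounded factors.

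For (iii), take $\nu=0$ again. We have $\kappa_a=1$ and $|\kappa_b|=|\kappa_c|=q$. Assume that some letter $\alpha$ of $u$ is followed by a different letter. This produces a factor of absolute value at least $q$ in $r(u)$. If $\star\ne a$, reaching the first letter $\alpha$ produces another factor $q$. No factor is smaller than $1$, hence $|r(u)|\ge q|\kappa_\star|>|\kappa_\star/\kappa_{\star'}|$.

Since $\gamma$ is never followed by $\beta$, two kinds of non-exceptional paths remain. The first consists of letters $\beta$, then $n\ge1$ letters $\gamma$, then letters $\alpha$. It satisfies $|r(u)|=q$ and $r(u)-\kappa_b=(1-\omega)(\varpi^{n+1}-\varpi)$. The second consists of letters $\beta$ and then letters $\gamma$. It satisfies $r(u)=1$ and $r(u)-\kappa_b/\kappa_c=(\omega-1)\varpi^2$. The inequalities of (iii) hold in all cases. They survive relative errors smaller than $q^{-1}$, hence persist for small $\nu$ by Lemma~\ref{lem:straight}. The assertion on exceptional paths is the definition of $\kappa_\star$.
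\end{proof}

We fix such a $\nu$, small enough that $|\nu|<1$, $|\det\alpha|<1$, $|\kappa_b|=|\kappa_c|=q$ and the forms $\varphi_\star$ are pairwise independent. Note that $\varphi_b(\xi)=\varphi_b(x_a)-1\ne0$. In Sections~\ref{sec:model} and~\ref{sec:routes}, the constants in $O(1)$ and $\asymp$ depend only on $k$ and $\nu$.

\subsection{Adding a third coordinate}

We embed $k^2$ in $W=k^3$, extend $\alpha,\beta,\gamma,R$ by the identity on the third coordinate, and extend the linear forms by zero. Each of $\alpha,\beta,\gamma$ now fixes a plane pointwise, and we choose a basis of this plane.

Let $\theta\ge1$ be an integer. Set
\[(\zeta,\mu_1,\mu_2):=\begin{cases}(1+\varpi^\theta,\,3,\,3)&\text{in case (A)};\\(\varpi^\theta,\,4,\,2)&\text{in case (C)}.\end{cases}\]
For each side $\sigma$, set $\kappa_a^\sigma:=\zeta^{\sigma-1}$, and $\kappa_\star^\sigma:=\zeta^{\sigma-1}\kappa_\star(1+\varpi^{\mu_\sigma\theta})$ for $\star\in\{b,c\}$. Define
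\[x_\star^\sigma:=(x_\star,\kappa_\star^\sigma),\qquad
\varphi_\star^\sigma:=(\varphi_\star,-1/\kappa_\star^\sigma),\qquad
n_\star^\sigma:=\varphi_\star^\sigma(x_\star^{\bar\sigma})=1-\kappa_\star^{\bar\sigma}/\kappa_\star^\sigma.\]
We have $\varphi_\star^\sigma(x_\star^\sigma)=0$ and
\begin{equation}\label{eq:n}
\lv{n_\star^1}=\lv{n_\star^2}=-\theta\ \text{ in case (A)},\qquad \lv{n_\star^1}=0,\ \lv{n_\star^2}=\theta\ \text{ in case (C)}.
\end{equation}
Let $E_\star\in\SL_3(k)$ have as columns $x_\star^1$, $x_\star^2$ and a vector of $k^2$ killed by $\varphi_\star$. It diagonalizes the matrix of type $\star$, and the row of index $\bar\sigma$ of $E_\star^{-1}$ is $\varphi_\star^\sigma/n_\star^\sigma$.

Define $r^\sigma(u)$ like $r(u)$, using $x_\star^\sigma$ and $\varphi_\star^\sigma$ at the infinite ends. It equals $r(u)-\kappa_\star^\sigma/\kappa_{\star'}^\sigma$ if $u$ is bi-infinite, and $r(u)$ otherwise. If $u$ is not a line, Lemma~\ref{lem:two} gives
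\begin{equation}\label{eq:rsigma}
|r^\sigma(u)|\asymp\begin{cases}q^{-\mu_\sigma\theta}&\text{if $u$ is exceptional};\\|r(u)|&\text{otherwise}.\end{cases}
\end{equation}

We need these bases to survive approximation in a lattice, so we separate the repeated eigenvalues.

\begin{lemma}\label{lem:split}
There are matrices $\tilde\beta,\tilde\gamma$ and $\tilde E_\star$, arbitrarily close to $\beta,\gamma$ and $E_\star$, such that $\tilde\beta R\tilde\gamma$, $\tilde\beta$ and $\tilde\gamma$ each have three distinct eigenvalues and are diagonalized by $\tilde E_a$, $\tilde E_b$ and $\tilde E_c$ respectively.
\end{lemma}
\begin{proof}
Let $T$ be a $3\times3$ matrix with $T_{33}=0$. Restrict it to the fixed plane of type $\star$ and project back along the third eigenvector. In the basis $(x_\star,e_3)$, this compression has entries $\varphi_\star Tx_\star$, $\varphi_\star Te_3$, $e_3^*Tx_\star$ and $0$. The $x_\star$ are pairwise independent, and so are the $\varphi_\star$. We may therefore prescribe the first three entries for any two types at once.

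Let $N_\star$ be an endomorphism of the fixed plane with eigenvectors $x_\star^1,x_\star^2$ and distinct eigenvalues. Subtracting a scalar, we may assume that its last entry is $0$. Choose $T_b$ with compressions $N_b$ and $N_a$, and $T_c$ with compressions $N_c$ and $0$ for the types $c$ and $a$. Set $\tilde\beta:=(1+\epsilon T_b)\beta$ and $\tilde\gamma:=\gamma(1+\epsilon T_c)$, so that $\tilde\beta R\tilde\gamma=(1+\epsilon T_b)\alpha(1+\epsilon T_c)$. For small $\epsilon\ne0$, the perturbed matrix of type $\star$ has an invariant line and an invariant plane close to the original ones. On the plane, it acts as $1+\epsilon N_\star$ up to terms of order $\epsilon^2$. We conclude by Hensel's lemma.
\end{proof}

\subsection{Generators and frames}

Define $\Xi\colon W'\to W$ and $Z\colon W\to W'$ by $(\Xi,Z):=(\xi,\varphi_b)$ in case (A), and by the symmetric matrices $\Xi:=\xi\,{}^t\xi$ and $Z:={}^t\varphi_b\,\varphi_b/\varphi_b(\xi)$ in case (C). They have rank one and satisfy $1+\Xi Z=R$. Set
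\[u_b:=\begin{pmatrix}1&\Xi\\0&1\end{pmatrix},\qquad l_c:=\begin{pmatrix}1&0\\Z&1\end{pmatrix},\qquad u_c=l_b:=1,\qquad \tilde\beta_b:=\tilde\beta,\quad\tilde\beta_c:=\tilde\gamma.\]
The generators of the model are the elements
\[\mathbf f:=l_f\,D(t_f)\,m(\tilde\beta_f)\,u_f\in H(k),\qquad f\in\{b,c\}.\]
We write $\mathbf g$ for the image of a word $g$. We set $\ell_f:=4\lv{t_f}$ in case (A) and $\ell_f:=2\lv{t_f}$ in case (C).

For the corners $i=(b,b),(c,c),(b,c),(c,b)$, let $(E_i,R_i)$ be respectively $(\tilde E_b,1)$, $(\tilde E_c,1)$, $(\tilde E_a,1)$ and $(\tilde\gamma\tilde E_a,R)$. If $i=(e,f)$, we may write $u_fl_e=v_i^-m(R_i)v_i^+$, with $v_i^-,v_i^+\in H(k)$ lower and upper block unitriangular. Define
\begin{equation}\label{eq:frame}
h_i:=l_e\,(v_i^+)^{-1}\,m(E_i)=u_f^{-1}\,v_i^-\,m(R_iE_i).
\end{equation}
The matrix $\delta_i:=E_{i^+}^{-1}\tilde\beta_fR_iE_i$ is diagonal. Its first two entries are units, and the third has absolute value $|\nu|$, $|\varpi|$, $1$ or $|\det\alpha|$. With $a_i:=D(t_f)m(\delta_i)$, formula \eqref{eq:frame} gives
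\begin{equation}\label{eq:almost}
h_{i^+}^{-1}\,\mathbf f\,h_i=v^+a_iv^-=\big(a_iv^-a_i^{-1}\big)\;a_i\;\big((v^-)^{-1}a_i^{-1}v^+a_iv^-\big),
\end{equation}
for block unitriangular matrices $v^\pm$ independent of $t_f$. The two outer factors tend to $1$ as $|t_f|\to\infty$. By Lemma~\ref{lem:closing} applied to $H$, there are frames $\hat h_i\in H(k)$, tending to $h_i$ as $|t_b|,|t_c|\to\infty$, such that
\[d_i:=\hat h_{i^+}^{-1}\,\mathbf f\,\hat h_i\]
is diagonal and $a_i^{-1}d_i$ tends to $1$.

\subsection{Coefficients of seams}

\begin{notation}
To each side $\sigma$, we attach two indices of the standard representation: $+_\sigma:=\sigma$, and $-_\sigma:=4$ in case (A), $-_\sigma:=3+\bar\sigma$ in case (C).

The \emph{matrix} of a seam $(i,g,j)$ on the side $\sigma$ is $M:=\hat h_j^{-1}\mathbf g\hat h_i$. For signs $\eta$ and $\eta'$, its \emph{coefficient from $\eta$ to $\eta'$} is the entry in the column $\eta_\sigma$ and the row $\eta'_{\bar\sigma}$. We \emph{normalize} the four coefficients by multiplying the row $+_{\bar\sigma}$ by $n^\sigma_{\star'}$ and, in case (C), the column $-_\sigma$ by $n^\sigma_\star$, where $\star$ and $\star'$ are the types of $i$ and $j$. We let $J_{\eta\eta'}$ be the value of $\lv{\cdot}$ on the normalized coefficient from $\eta$ to $\eta'$.

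For an overlapping seam, we set $(\mu^+,\mu^-):=(\mu_\sigma,0)$ if it goes from black to white. If it goes from white to black, we set $(\mu^+,\mu^-):=(0,0)$ in case (A) and $(0,\mu_\sigma)$ in case (C).
\end{notation}

\begin{proposition}\label{prop:seams}
Given $\theta$, we can choose the matrices of Lemma~\ref{lem:split} and a constant $C$ so that the following holds whenever $|t_b|$ and $|t_c|$ are large enough.
\begin{enumerate}
\item The reduced words $\mathbf g$ in $\mathbf b^{\pm1},\mathbf c^{\pm1}$ are $C$-straight, and $\|\mathbf g\|\ge q^{|g|}$.
\item The four coefficients of a non-overlapping seam have absolute value at least $\|M\|/C$, and the four numbers $J_{\eta\eta'}$ differ by $O(1)$.
\item For a seam that overlaps along an edge labelled $f$, we have
\[J_{++}=-\mu^+\theta+O(1),\quad J_{--}=-\mu^-\theta+O(1),\quad J_{-+}=O(1),\quad J_{+-}=-\ell_f+O(1).\]
Except for the one from $+$ to $-$, the coefficients have non-zero absolute values independent of $t_b$ and $t_c$. The same holds at the tail of the edge, except for the coefficient from $-$ to $+$.
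\end{enumerate}
\end{proposition}
\begin{proof}
We first use the unperturbed matrices $\beta_b=\beta$, $\beta_c=\gamma$ and $E_\star$, and let $|t_f|$ tend to infinity. After division by powers of $t_f$, the matrices $\mathbf f$ and $\mathbf f^{-1}$ converge to
\[l_f\diag(\beta_f,0)\,u_f\qquad\text{and}\qquad u_f^{-1}\diag(0,\beta_f^*)\,l_f^{-1},\]
where $x^*$ stands for $\det x$ in case (A) and for ${}^tx$ in case (C). Let $g_\infty$ be the product of these limits along a reduced word $g$, and cut $g$ into maximal forward and backward runs. A forward run $w$ contributes $Q(w)\oplus1$, and a backward run $w^{-1}$ contributes $(Q(w)\oplus1)^*$. A turn from forward to backward contributes $\pm Z$, and the opposite turn contributes $\pm\Xi$.

Since $Z$ and $\Xi$ have rank one, each inner run gives a scalar factor. Apart from signs and the constant $\varphi_b(\xi)$ in $Z$, this factor is $r(w)$, or $\det Q(w)$ for a backward run in case (A). By Lemma~\ref{lem:two}, it is comparable to the norm of the contribution of the run. The same is then true of the vectors and forms given by the two outer runs. A cut affects at most two runs, so the limit words are uniformly straight.

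Consider now a seam $(i,g,j)$ and signs $\eta,\eta'$. Extend $g$ to a bi-infinite path that arrives along the first line in the direction $\eta$ and leaves along the second line in the direction $\eta'$. By \eqref{eq:frame}, after normalization, the relevant column of $h_i$ and row of $h_j^{-1}$ supply the data attached to these two rays. For forward rays, these are $x_\star^\sigma$ and $\varphi_{\star'}^\sigma$, which become $\gamma x_a^\sigma$ and $\varphi_a^\sigma\beta$ at the corner $(c,b)$. For backward rays, they are the transposed data of the reversed rays in case (C), and scalars of absolute value $\asymp1$ in case (A).

If the extended path is reduced, the normalized coefficient of $h_j^{-1}g_\infty h_i$ is therefore the product of the factors of its runs, with $r^\sigma$ in place of $r$. All but boundedly many of them are inner runs of $g$. By Lemma~\ref{lem:two} and \eqref{eq:rsigma}, the coefficient has absolute value $\asymp\|g_\infty\|$, with one exception: it has absolute value $\asymp q^{-\mu_\sigma\theta}$ when the path is exceptional or, in case (C), when its reverse is.

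For a non-overlapping seam, the four extended paths are reduced and the exception does not occur. For an overlapping seam, the only non-reduced path is the one from $+$ to $-$ at the head, and the one from $-$ to $+$ at the tail. The exception occurs from $+$ to $+$ if the seam goes from black to white and, in case (C), from $-$ to $-$ if it goes from white to black.

By Lemma~\ref{lem:straight}, straightness and the absolute values of these non-zero coefficients are preserved, up to the powers of $t_f$ that we divided by, when $\epsilon$ is small and $|t_b|,|t_c|$ are large. The same lemma gives the lower bound on $\|\mathbf g\|$. Finally, if $i$ and $j$ are the corners at the tail of a common edge, we have $M_{\mathrm{head}}=d_jM_{\mathrm{tail}}d_i^{-1}$. This yields $J_{+-}=-\ell_f+O(1)$.
\end{proof}

\section{Uniqueness of the leading term}\label{sec:routes}

\subsection{Routes along a chain}

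For a corner $i=(e,f)$, let $p_i$ be the value of $\lv{\cdot}$ on the quotient of the entries of indices $+_\sigma$ and $-_\sigma$ of $d_i$. It does not depend on $\sigma$, and $p_i=\ell_f+O(1)$. Let $p_\star$ be the sum of the $p_i$ over the corners of type $\star$, and set
\[\lambda_\star:=m\big(\diag(\varpi^{p_\star},\varpi^{-p_\star},1)\big).\]
Let $N_a,N_b,N_c$ be positive integers. The \emph{matrix} of a crossing $\tau_j^{\pm1}w$ from $i$ to $j$, along a line of type $\star$, is the diagonal matrix $\lambda_\star^{\pm N_\star}d_w$, where $d_w:=\hat h_j^{-1}\mathbf w\hat h_i$.

\begin{definition}
A \emph{route} along a chain with $r$ crossings is a sequence of signs $(\eta_1,\dotsc,\eta_r)$. It selects the entry of index $(\eta_n)_\sigma$ in the matrix of the $n$-th crossing, where $\sigma$ is the side that this crossing enters, and the coefficient from $\eta_n$ to $\eta_{n+1}$ of the $n$-th seam. The \emph{size} of the route is the product of the absolute values of all these scalars.
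\end{definition}

\begin{proposition}\label{prop:unique}
If $\theta$ is large enough, there exist $t_b$ and $t_c$, both of arbitrarily large absolute value, with the following property. For all $N_a,N_b,N_c$, every chain and all signs $\eta_1,\eta_r$, exactly one route from $\eta_1$ to $\eta_r$ has maximal size.
\end{proposition}

The next two subsections contain the proof.

\subsection{A system of partial translations}

Fix a chain and $\eta_1$. We use the normalized coefficients of the seams and transfer the normalizing factors to the adjacent crossings, which does not change the sizes.

Consider the largest size of an initial route $(\eta_1,\dotsc,\eta_n)$ with $\eta_n=+$, and the largest one with $\eta_n=-$. Let $z_n$ be the logarithm in base $q$ of their quotient. We have $z_1=\pm\infty$, and $z_n\in\Z$ for $n\ge2$. We say that a \emph{tie} occurs at the $n$-th seam if $z_n=J_{-\eta}-J_{+\eta}$ for some sign $\eta$. In the absence of ties, each sign of a maximal route is determined by the next one. It is thus enough to rule out ties.

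Passing through a seam transforms $z$ into
\begin{equation}\label{eq:seammap}
\max(z+J_{++},\,J_{-+})-\max(z+J_{+-},\,J_{--}).
\end{equation}
Apply Proposition~\ref{prop:seams}. If the seam does not overlap, a tie requires $z=O(1)$, and \eqref{eq:seammap} is always $O(1)$. If it overlaps along $f$, ties occur exactly at the two ends of an interval
\[\big(\mu^+\theta+O(1),\ \ell_f-\mu^-\theta+O(1)\big),\]
which we call its \emph{window}. The map \eqref{eq:seammap} is constant on each side of the window. Inside, it is the translation by $J_{++}-J_{--}=(\mu^--\mu^+)\theta+O(1)$, an integer independent of $t_b$ and $t_c$.

To describe crossings, attach to the type $\star$ an oriented circle of length $p_\star$, on which its corners are marked, the arc from $i$ to $i^+$ having length $p_i$. The arcs correspond to the edges. A value $z$ at a corner defines a \emph{position}, namely the point at signed distance $z$ behind this corner. The matrix $d_w$ changes both $z$ and the corner, but not the position. The matrix $\lambda_\star^{\pm N_\star}$ changes $z$ by a multiple of $p_\star$. By \eqref{eq:n}, the normalizing factors of a crossing that leaves the side $\sigma$ add $o_\sigma\theta$ to $z$, where
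\[(o_1,o_2)=(1,1)\ \text{ in case (A)},\qquad (o_1,o_2)=(1,-1)\ \text{ in case (C)}.\]

We write $\sfB_\sigma(x)$ or $\sfW_\sigma(x)$ for a position just before a seam on the side $\sigma$, on a black or white circle, at distance $x\theta$ behind the head of an edge $f$. We set $\Lambda:=\ell_f/\theta$. A \emph{step} is a seam followed by a crossing. It is \emph{free} if the seam overlaps and $z$ lies inside its window. A free step changes the color and the side, and adds $\mu^--\mu^++o_\sigma$ to $x$. Up to errors $O(1)/\theta$, we obtain the following table, where the side is irrelevant in case (A).
\[\begin{array}{c|cc|cccc}
&\multicolumn{2}{c|}{\text{case (A)}}&\multicolumn{4}{c}{\text{case (C)}}\\
&\sfB&\sfW&\sfB_1&\sfW_2&\sfB_2&\sfW_1\\ \hline
\text{window}&(3,\Lambda)&(0,\Lambda)&(4,\Lambda)&(0,\Lambda-2)&(2,\Lambda)&(0,\Lambda-4)\\
\text{translation}&-2&+1&-3&+1&-3&+5
\end{array}\]

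We call the corners and the ends of the windows \emph{critical}. A tie can only occur within distance $O(1)$ of a critical position. We call \emph{source} a position reached by a step that is not free. Up to distance $O(1)$, a source is a corner moved by $o_\sigma\theta$, or the translate of an end of a window. The first step is never free, so every later position is obtained from a source by a sequence of free steps. Away from the corners, a position allows at most one free step, along the edge that contains it. We are left with the task of following the orbits of the sources.

\subsection{Orbits of the sources}

We take $\theta$ large with respect to the constants in $O(1)$. The coordinates below are given up to errors $O(1)/\theta$.

\medbreak

$\bullet$ \emph{Case} (A). The sources are $\sfB(1)$, $\sfW(1)$ and $\sfW(\Lambda-2)$. The first one lies outside its window. The second one moves to $\sfB(2)$, which also does. None of these positions is critical. The third source has the orbit
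\[\sfW(\Lambda-2),\ \sfB(\Lambda-1),\ \sfW(\Lambda-3),\ \sfB(\Lambda-2),\ \dotsc,\]
which goes down the edge until a black position leaves the window. Its white positions lie in $[1,\Lambda-2]$ and its black positions in $[2,\Lambda-1]$. The only critical position that it can approach is $\sfB(3)$.

\medbreak

$\bullet$ \emph{Case} (C). There are eight sources. The four sources $\sfB_2(1)$, $\sfB_1(1)$, $\sfW_1(\Lambda-1)$ and $\sfW_1(\Lambda-3)$ lie outside their windows. The source $\sfW_2(1)$ moves to $\sfB_1(2)$, which also does. None of these positions is critical.

The orbits of $\sfB_1(\Lambda-1)$ and $\sfW_2(\Lambda-3)$ alternate between $\sfB_1$ and $\sfW_2$, and go down by about $2$ every two steps. Their white positions lie in $[1,\Lambda-3]$ and their black positions in $[2,\Lambda-1]$. They can only approach the critical position $\sfB_1(4)$.

The orbit of $\sfB_2(5)$ alternates between $\sfB_2$ and $\sfW_1$, and goes up by about $2$ every two steps. Its white positions lie in $[2,\Lambda-3]$ and its black positions in $[5,\Lambda+1]$. It can only approach the critical positions $\sfW_1(\Lambda-4)$ and $\sfB_2(\Lambda)$. If it passes beyond $\sfB_2(\Lambda)$, it lands on the preceding edge at some $\sfB_2(x)$ with $x\le1$, which lies outside the window.

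\medbreak

In both cases, a tie can only come from an orbit that starts near one end of an edge $f$ and reaches a critical position near the other end. Along such an orbit, two consecutive steps add to $z$ an integer $\Delta$, with $|\Delta|\ge\theta-O(1)$. This integer depends on $f$ and on the side of the black positions, but not on $t_b$ or $t_c$. The source and the position of the tie, measured from their respective ends of the edge, range over sets of $O(1)$ integers that do not depend on $t_b$ or $t_c$ either.

A tie therefore forces $\ell_f$ to lie in one of $O(1)$ fixed residue classes modulo the integers $\Delta$. Among the multiples of $4$, these classes have density $O(1)/\theta$, which is less than $1$ for large $\theta$. We may thus choose $\ell_b$ and $\ell_c$ arbitrarily large outside them. This proves Proposition~\ref{prop:unique}.\qed

\section{Surface subgroups of lattices}\label{sec:lattice}

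\subsection{Reductions}\label{sec:reductions}

Let $G$ be as in Theorem~\ref{introthm:main}, and let $\Gamma$ be a lattice of $G(k)$. It has property (T), hence is finitely generated. The image in $G(k)$ of the $k$-points of the simply connected cover is a closed normal subgroup, with compact abelian quotient of finite exponent (see \cite[I.2.3]{Mar91}). It thus contains a finite index subgroup of $\Gamma$, whose preimage is a lattice. A surface group is torsion-free and injects into any quotient by a finite subgroup, so we may assume that $G$ is simply connected. It is then a Weil restriction, and we may assume that it is absolutely almost simple.

If $\Gamma$ is not cocompact, then $k$ has positive characteristic, and we use the arithmeticity theorem (\cite[Chapter~IX]{Mar91}, \cite{Ven88}). Up to an isomorphism of topological groups and passage to a finite index subgroup, $G$ is defined over a global field $\K$, the field $k$ is its completion at a place $v_0$, and $\Gamma\subset G(\K)$ is a $\{v_0\}$-arithmetic subgroup. We assume that this is so.

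We denote by $\calZ(z)$ the centralizer of $z$ in $G(k)$.

\begin{lemma}\label{lem:coset}
There is a coset $\Gamma'$ of a finite index subgroup of $\Gamma$ such that, for all $x,y\in\Gamma'$ and $z\in\{x,y,xy\}$, the group $\Gamma\cap\calZ(z)$ is cocompact in $\calZ(z)$.
\end{lemma}
\begin{proof}
If $\Gamma$ is cocompact, it is classical that the conclusion holds for all $z\in\Gamma$. Otherwise, let $v\ne v_0$ be a place at which $G$ splits. By strong approximation \cite{Pra77}, the closure of $\Gamma$ in $G(\K_v)$ is a compact open subgroup. Over $\K_v$, the group $G$ has an anisotropic maximal torus, for instance an unramified one of Coxeter type. The closure of $\Gamma$ contains an element $x_0$ of this torus such that $x_0$ and $x_0^2$ are regular. The regular semisimple elements with anisotropic centralizer form an open set. Let $\Gamma'$ be the set of elements of $\Gamma$ lying in a small enough coset neighborhood of $x_0$. The centralizer of $z$ is then a $\K$-anisotropic torus, and its arithmetic subgroups are cocompact (see \cite[I.3.2]{Mar91}).
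\end{proof}

\subsection{Approximating the pair of pants}

We use the notation of Section~\ref{sec:cases}, and fix $\theta$ and the matrices of Lemma~\ref{lem:split} as in Propositions~\ref{prop:seams} and~\ref{prop:unique}.

\begin{definition}
In case (C), the \emph{leading weights} of the side $\sigma$ are the two weights $\eps_x$ with $x\in\{+_\sigma,-_\sigma\}$. In case (A), they are the three weights $\eps_x-\eps_y$ with $x\in\{+_\sigma,-_\sigma\}$ and $y\in\{+_{\bar\sigma},-_{\bar\sigma}\}$, the two signs not being both negative. For a seam on the side $\sigma$, a \emph{leading block} is a block from a leading weight space of $\sigma$ to one of $\bar\sigma$.
\end{definition}

\begin{proposition}\label{prop:approx}
There exist $t_b,t_c$ as in Proposition~\ref{prop:unique}, elements $b',c'\in\Gamma'$, frames $h'_i\in G(k)$ and a constant $C_1\ge1$ with the following properties.
\begin{enumerate}
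\item For each corner $i=(e,f)$, we have $(h'_{i^+})^{-1}f'h'_i=d_ik_i$, where $k_i\in G_0$ is an isometry of $V$.
\item Let $(i,g,j)$ be a seam with matrix $M$, let $g'$ be the word $g$ in $b',c'$, and set $M':=(h'_j)^{-1}g'h'_i$. Each leading block of $M'$ is a scalar multiple of an isometry, and has the same norm as the corresponding block of $M$.
\item This norm is at least $\|M'\|_V/C_1$ and at least $q^{|g|}/C_1$.
\end{enumerate}
\end{proposition}
\begin{proof}
By the Howe--Moore theorem \cite{HM79}, $G(k)$ acts in a mixing way on its quotient by any lattice. Hence, for non-empty open subsets $U$ and $U'$ of $G(k)$, the set $UD(t)U'$ meets $\Gamma'$ as soon as $|t|$ is large. Given a neighborhood $K''$ of $1$, we thus find $f'\in\Gamma'\cap K''\mathbf fK''$ whenever $|t_f|$ is large. By \eqref{eq:almost} and Lemma~\ref{lem:closing}, if $K''$ is small, there are frames $h'_i$ that satisfy (i) and are as close to $h_i$ as we wish.

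By Proposition~\ref{prop:seams} and Lemma~\ref{lem:blocks}, the reduced words in $\mathbf b,\mathbf c$ are straight on $V$, with a constant independent of $t_b$ and $t_c$. For any $\delta>0$, Lemma~\ref{lem:straight} therefore allows us to choose $K''$ so that, for large $|t_b|$ and $|t_c|$, all seams satisfy
\[\|M'-M\|_V\le\delta\,\|M\|_V.\]
This holds at both ends of the edge for overlapping seams. An isometry remains an isometry under a perturbation of norm less than $1$. So, for small $\delta$, (ii) holds for every block of $M$ whose norm is at least a fixed multiple of $\|M\|_V$, independent of $t_b$ and $t_c$.

By Lemma~\ref{lem:blocks}, the scalar of a leading block of $M$ is a coefficient of the seam in case (C). In case (A), the block from $\eps_x-\eps_y$ to $\eps_{x'}-\eps_{y'}$ has as scalar the coefficient of the seam from $x$ to $x'$, multiplied by the coefficient of the reversed seam from $y'$ to $y$. Proposition~\ref{prop:seams}(ii) thus settles the non-overlapping seams.

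For an overlapping seam, $M$ stays bounded, and we claim that each leading block has a non-zero norm independent of $t_b,t_c$ at the head or at the tail. In case (C), this is Proposition~\ref{prop:seams}(iii). In case (A), a failure at both ends would require one of the two coefficients to go from $+$ to $-$ and the other from $-$ to $+$. Then $x,y$ or $x',y'$ would both be negative, which is excluded. This proves the claim. By (i), property (ii) for a block at the tail implies it at the head.

We now fix $t_b$ and $t_c$. Part (iii) follows from Proposition~\ref{prop:seams}, since there are only finitely many overlapping seams.
\end{proof}

\subsection{Bending inside the lattice}

Let $i$ be one of the corners $(b,b)$, $(c,c)$, $(b,c)$, let $\star$ be its type, and let $z$ be $b'$, $c'$ or $b'c'$ respectively. By Proposition~\ref{prop:approx}(i), the element $s:=h'_i\lambda_\star(h'_i)^{-1}$ belongs to $\calZ(z)$. By Lemma~\ref{lem:coset}, the quotient of $\calZ(z)$ by $\Gamma\cap\calZ(z)$ carries a finite invariant measure. Given a neighborhood $\Omega$ of $1$ in $\calZ(z)$, Poincar\'e recurrence provides arbitrarily large integers $N_\star$ for which there exists
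\[s_i\in\Gamma\cap\Omega\,s^{N_\star}\,\Omega.\]
Set $s_{(c,b)}:=c's_{(b,c)}c'^{-1}$. The assignments $f\mapsto f'$, on both sides, and $\tau_i\mapsto s_i$ respect the relations \eqref{eq:square}. They define a homomorphism
\[\rho\colon\pi_1(\calX)\longrightarrow\Gamma.\]

\begin{lemma}\label{lem:crossing}
Let $\delta\in(0,1)$. If the neighborhoods $\Omega$ are small and the integers $N_\star$ are large, the following holds for every crossing $\tau_j^{\pm1}w$ from $i$ to $j$, of type $\star$, that enters the side $\sigma$. Let $S$ be its matrix and set $S':=(h'_j)^{-1}s_j^{\pm1}w'h'_i$. Then $\|S\|_V$ is attained on a leading weight of $\sigma$, it is at least $q^{N_\star+|w|}$, and
\[\|S'-\bar S\|_V\le\delta\,\|S\|_V,\]
where $\bar S$ acts on each leading weight space of $\sigma$ as $S$ times an isometry of that space, and vanishes on the other weight spaces.
\end{lemma}
\begin{proof}
The elements of $\Omega$ commute with $z$, so we can move them across $w'$ at the cost of at most one conjugation by $c'$. We get $S'=uSk_wu'$, where $k_w\in G_0$ is an isometry of $V$, and where $u$ and $u'$ are close to $1$ independently of $w$ and $N_\star$. Let $\bar S$ be the restriction of $Sk_w$ to the leading weight spaces, extended by zero. It remains to compare the weights.

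Set $Y:=N_\star p_\star\ge N_\star$. The values of $\lv{\cdot}$ on the entries of $S$ of indices $\sigma$, $\bar\sigma$ and $3$ are $X+Y$, $X-Y$ and $X-X'$. Here $X$ is the signed sum of the $\lv{t_f}$ along $w$, so that $|X|\ge|w|$, and $X'$ lies between $0$ and $X$ because $|t_b|$ and $|t_c|$ are large.

In case (C), the leading weights take the values $Y\pm X$, and the other weights take values at most $|X|$. In case (A), the fourth entry gives $-3X+X'$. Set $X'':=|4X-X'|\ge3|X|$. The leading weights take the values $Y\pm X''$ and $2Y$, whose maximum is $Y+\max(Y,X'')$. Every other weight listed in Section~\ref{sec:cases} takes a value at most $\max(X'',\,Y+2X''/3)$. In both cases, the weights that are not leading lie at least $Y/3$ below the maximum. The result follows.
\end{proof}

\subsection{Conclusion}

\begin{theorem}\label{thm:main}
Let $G$ be a connected almost $k$-simple group of $k$-rank at least $3$, and let $\Gamma$ be a lattice of $G(k)$. There is an injective homomorphism $\pi_1(\calX)\to\Gamma$ that is a quasi-isometric embedding.
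\end{theorem}
\begin{proof}
We make the reductions of Section~\ref{sec:reductions}, and construct $\rho$ as above, applying Lemma~\ref{lem:crossing} with $\delta<C_1^{-2}$. Consider a chain with $r$ crossings. Up to the frames at its two ends, its image is
\[\Theta:=S'_rM'_{r-1}S'_{r-1}\dotsm M'_1S'_1.\]
Let $\bar\Theta$ be the same product with $\bar S_n$ in place of $S'_n$. It is a sum of terms indexed by the choice of a leading weight at each crossing, and we call such a choice a \emph{$V$-route}. By Proposition~\ref{prop:approx}(ii), each term is a scalar multiple of an isometry between two weight spaces, and its norm is the one computed in the model. Let $\mathfrak s$ be the largest of these norms.

\medbreak

We first show that $\|\bar\Theta\|_V=\mathfrak s$. In case (C), the $V$-routes are the routes, and the norms are their sizes. In case (A), a $V$-route is a pair consisting of a route along the chain and a route along the reversed chain that are never both negative at the same crossing. The norm is the product of the two sizes.

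Two routes of maximal size always form such a pair when the $N_\star$ are large. Indeed, the four coefficients of a seam have bounded ratios, now that $t_b$ and $t_c$ are fixed. Suppose that both routes are negative at a crossing with matrix $S$ that enters $\sigma$. Changing this sign cannot increase either size, so that
\[\lv{S_{44}}\ge\lv{S_{\sigma\sigma}}-C_2\qquad\text{and}\qquad-\lv{S_{44}}\ge-\lv{S_{\bar\sigma\bar\sigma}}-C_2,\]
with $C_2$ independent of the chain and of the $N_\star$. Adding these inequalities gives $N_\star p_\star\le C_2$, which we may exclude.

In both cases, Proposition~\ref{prop:unique} now provides a $V$-route of norm $\mathfrak s$ that is strictly larger than all the others with the same first and last weights. By the ultrametric inequality, the corresponding block of $\bar\Theta$ has norm $\mathfrak s$, and so does $\bar\Theta$.

\medbreak

Next, we expand $\Theta$ by writing $S'_n=\bar S_n+(S'_n-\bar S_n)$. Consider a term in which the error is chosen on a non-empty set $I$ of crossings, and a leading weight is chosen at each of the other crossings. Complete it to a $V$-route by taking the largest leading weight at each $n\in I$. At most $2|I|$ seams are adjacent to $I$. By Lemma~\ref{lem:crossing} and Proposition~\ref{prop:approx}(iii), the term has norm at most $(\delta C_1^2)^{|I|}\,\mathfrak s<\mathfrak s$. It follows that $\|\Theta\|_V=\mathfrak s$.

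\medbreak

Finally, take the largest leading weight at every crossing. Let $w_n$ and $g_n$ be the words that appear in the crossings and in the seams. If $q^{N_\star-1}\ge C_1$ for every type, we obtain
\[\log_q\|\Theta\|_V\ge\sum_{n=1}^r(1+|w_n|)+\sum_{n=1}^{r-1}|g_n|,\]
and the right-hand side is the length of the chain. By Lemma~\ref{lem:chain}, there is a constant $C_3$ such that
\[\log_q\|\rho(x)\|_V\ge|x|-C_3\qquad\text{for all } x\in\pi_1(\calX),\]
where $|x|$ is the length of a shortest edge loop representing $x$. The kernel of $\rho$ is thus finite, hence trivial. Since $\log_q\|\cdot\|_V$ is bounded by a multiple of the word length of $\Gamma$, the homomorphism $\rho$ is a quasi-isometric embedding.
\end{proof}

\end{document}
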